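\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
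\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{center}
{\large\bf ON THE RELATIVE IRREGULARITY OF FIBRED SURFACES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\setcounter{section}{-1}
\section{Introduction}

Consider a smooth complex projective surface $S$ and a morphism $f:S\to B$ onto a smooth curve, with connected general fibre $F$ of genus $g\ge2$. The \emph{relative irregularity} $q_f=q(S)-g(B)$ is the dimension of the fixed part of the Jacobians of the fibres. The fibration is \emph{isotrivial} if its smooth fibres have constant moduli. Our subject is the size of $q_f$ when they do not. The starting point is:

\begin{theorem}[Xiao \cite{X1,X2}]
If $f$ is not isotrivial, then $q_f\le\frac{5g+1}6$. If moreover $B=\PP^1$, then $q_f\le\frac{g+1}2$.
\end{theorem}

Xiao conjectured the second bound over every base. Pirola \cite{Pi} and Albano--Pirola \cite{AP} found fibrations with $q_f=\frac g2+1$. Barja and Zucconi met the question when bounding the slope in terms of $q_f$, and expected that only the constant term is wrong \cite[\S3]{BZ}. The conjecture is now stated as $q_f\le\frac g2+1$. The main general result is:

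\begin{theorem}[Barja, Gonz\'alez-Alonso, Naranjo \cite{BGN}]
If $f$ is not isotrivial, then $q_f\le g-\mathrm{Cliff}(F)$.
\end{theorem}

See \cite{GST} for an extension, and \cite{Ca,FNP} for hyperelliptic, bielliptic and plane fibres. This bound has leading term $g/2$ only if the Clifford index is almost maximal, and it does not improve on Xiao's when $\mathrm{Cliff}(F)\le(g-1)/6$.

In \cite{BZ} double covers are treated separately, so that a stronger form of Clifford's theorem applies to the other fibrations. We push this further and exclude all covers of bounded degree. Call a curve \emph{$N$-primitive} if it has no morphism of degree $m$, $2\le m\le N$, onto another curve. Below, $N$ does not depend on $g$, so the Clifford index may stay bounded as $g$ grows.

\begin{theorem}\label{main}
For every $\ep>0$ there is an $N$ with the following property. Let $f$ be a non-isotrivial fibration whose general fibre $F$ is $N$-primitive.
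\begin{itemize}
\item[(i)] If $\Omega^1_S|_F$ is semistable, then $q_f\le(\frac12+\ep)g$.
\item[(ii)] In all cases, $q_f\le(\frac9{16}+\ep)g$.
\end{itemize}
\end{theorem}

In the language of \cite{BGN}, the hypothesis of (i) says that the Kodaira--Spencer class is not supported on a divisor of degree less than $g-1$. We do not prove the whole conjecture. Fibres which are covers of small degree are not treated, and in the unstable case there remains a gap of $g/16$.

The same method gives an asymptotically sharp Clifford theorem.

\begin{theorem}\label{cliff}
For every $\ep>0$ there is an $N$ such that, on every $N$-primitive curve of genus $g\ge2$:
\begin{itemize}
\item[(i)] a semistable rank two bundle $E$ with canonical determinant has $h^0(E)\le(\frac12+\ep)g$;
\item[(ii)] a line bundle $L$ of degree $d\in[0,2g-2]$ has $h^0(L)\le\frac{d^2}{4(g-1)}+\ep g$.
\end{itemize}
\end{theorem}

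For bounds in rank two in terms of the Clifford index, see \cite{LN}. Part (ii) is in the spirit of the conjectures of Eisenbud and Harris \cite{Ha}.

The idea is that a rank two bundle with too many sections extends to a ruled surface containing the curve, and the ruling gives a cover of small degree. In \S1 we fix notation for the wedge product of sections, which underlies the arguments of \cite{X2,CP}. In \S2 we pass to an extremal space of sections, a device familiar from additive combinatorics \cite{Pe}. In \S3 we construct the surface. The Pl\"ucker relations produce commuting operators, as in the theory of flat bilinear forms of Cartan and Moore \cite{Mo}, and the surface is swept out by their eigenvectors, much like the focal loci of \cite{CS}. The two theorems are deduced in \S4.

\section{Preliminaries}

Let $C$ be a smooth complex projective curve of genus $g\ge2$. We often write line bundles additively. $\End_0$ denotes traceless endomorphisms.

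\begin{definition}
A \emph{system} on $C$ is a rank two bundle $E$ with $H^0(K_C-\det E)\ne0$, together with a subspace $V\subset H^0(E)$ generating $E$. Put $n=\dim V$, and let $T\subset H^0(\det E)$ be the span of $V\wedge V$. The system is \emph{saturated} if a general $\eta\in V$ satisfies
\begin{equation}\tag{S}
a\in H^0(E),\quad \eta\wedge a\in T\quad\Longrightarrow\quad a\in V .
\end{equation}
\end{definition}

A system with $V=H^0(E)$ is saturated. We regard $\ell\in T^*$ as an alternating form on $V$ and write $V_\ell$ for its kernel. For instance, evaluation $\ev_\gamma$ at $\gamma\in C$ has kernel $V(-\gamma)$. For a plane $\Pi=\la\eta,u\ra\subset V$ set
\begin{align*}
\cK(\Pi)&=\{\theta\in\Hom(\Pi,V):\ \theta\eta\wedge u+\eta\wedge\theta u=0\text{ in }T\}\ \supset\ \mathfrak{sl}(\Pi),\\
W(\eta,u)&=\cK(\Pi)\eta=\{v\in V:\ u\wedge v\in\eta\wedge V\},\\
\Ann\Pi&=\{\ell\in T^*:\ \Pi\subset V_\ell\},\qquad b(\Pi)=\dim\Ann\Pi .
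\end{align*}
Then $\dim\cK(\Pi)=2n-\dim T+b(\Pi)$. We call $\Pi$ \emph{regular} if $b(\Pi)=0$, that is, if $\Pi\wedge V=T$. Finally, put
\[
k(V)=\min_\Pi\dim\cK(\Pi),\qquad \tau(V)=\dim\{\Theta\in\End_0E:\Theta V\subset V\},\qquad r(V)=k(V)-\tau(V).
\]
A general $\eta$ has no zeros, so $\dim\eta\wedge V=n-1$. Hence $k(V)\le n+1$ and $n-1\le\dim T\le g$. For traceless $\Theta$ we have $\eta\wedge\Theta a=-\Theta\eta\wedge a$. So
\begin{equation}\label{endo}
\text{if $\eta$ satisfies (S), $\Theta\in\End_0E$ and $\Theta\eta\in V$, then }\Theta V\subset V .
\end{equation}

\begin{remark}\label{gen}
Let $\Pi=\la\eta,u\ra$ be general. By Kleiman's transversality theorem, the divisor $\Gamma=\Gamma(\Pi)$ of $\eta\wedge u$ is reduced, and each $\gamma\in\Gamma$ is a zero of exactly one section $\eta_\gamma=\eta-x_\gamma u$.

(a) For $\theta\in\cK(\Pi)$ we can write $(\theta\eta_\gamma)(\gamma)=\lambda_\gamma(\theta)u(\gamma)$. All the $\lambda_\gamma(\theta)$ vanish exactly when $\theta$ extends to a traceless endomorphism of $E$. So, if $V$ is saturated, $\lambda:\cK(\Pi)\to\CC^\Gamma$ has rank $r(V)$.

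(b) The pairs $(\Pi,\gamma)$ form an irreducible variety. Let $V'\supset\Pi$ be a subspace depending rationally on $\Pi$, and possibly on further linear parameters. Then $V'$ generates $E$ at all points of $\Gamma$ or at none, and in the latter case $V'=\Pi$. In particular, $\cK(\Pi)\Pi$ generates $E$ if $k(V)>3$.
\end{remark}

\begin{lemma}\label{kernel}
Let $(E,V)$ be saturated. Let $\cD\subset\Gr(2,V)$ be an irreducible variety whose planes fill a dense subset of $V$. Assume that a general $P\in\cD$ generically generates $E$ and has $b(P)=b\ge1$. Take $\ell\in\Ann P$ general, of rank $2s$, and let $\phi$ be the codimension at $P$ of $\cD\cap\Gr(2,V_\ell)$ in $\Gr(2,V_\ell)$. Then $V_\ell$, with the subsheaf $E_\ell$ that it generates, is a saturated system, and
\[
k(V_\ell)\ \ge\ 2n-\dim T+b+\max\{\phi-\codim\cD,\,-4s\}.
\]
Every $\Theta\in\End_0E$ which preserves $V_\ell$ preserves $V$.
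\end{lemma}

\begin{proof}
Let $\Sigma\subset T^*$ be the cone swept out by $\ell$. Clearly $\dim\Sigma\ge b$, and counting the pairs $(P,\ell)$ gives $\dim\Sigma=4s+b+\phi-\codim\cD$. The rank is locally constant on $\Sigma$ at $\ell$, so the tangent space $T_\ell\Sigma$ annihilates $V_\ell\wedge V_\ell$. Hence $k(V_\ell)\ge2(n-2s)-\dim T+\dim\Sigma$.

The variety of pairs $(\ell,\eta)$ with $\eta\in V_\ell$ dominates $V$. So a general $\eta\in V_\ell$ satisfies (S) for $V$, and \eqref{endo} gives the last claim. By generic smoothness, for each $\dot\eta\in V$ there is $\dot\ell\in T_\ell\Sigma$ with $\dot\ell(\eta,\cdot)+\ell(\dot\eta,\cdot)=0$. Suppose that $\eta\wedge a$ lies in the span of $V_\ell\wedge V_\ell$. Then $a\in V$, and $\ell(\dot\eta,a)=0$ for all $\dot\eta$. Thus $a\in V_\ell$.
\end{proof}

We shall quote two results on a smooth projective surface $X$.

\begin{theorem}[Bogomolov \cite{Bo}]\label{bog}
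If a rank two bundle $\cE$ on $X$ has $c_1^2>4c_2$, there is an exact sequence $0\to L\to\cE\to M\otimes I\to0$, where $L$ and $M$ are line bundles, $I$ is the ideal of a finite scheme, $L-M$ is big and $(L-M)^2\ge c_1^2-4c_2$.
\end{theorem}

\begin{theorem}[Miyaoka--Mori \cite{MM}]\label{mm}
Let $G$ be a nef divisor and $D$ an irreducible curve on $X$ with $K_XD<0$. Through each point of $D$ there is a rational curve $R$ with $GR\le4\,GD/(-K_XD)$.
\end{theorem}

\section{Extremal systems}

This section and the next are devoted to the following statement.

\begin{theorem}\label{key}
For every $\ep>0$ there is an $N$ such that every saturated system on an $N$-primitive curve has $r(V)<\ep g$.
\end{theorem}

Suppose that $C$ is $N$-primitive and carries a saturated system with $r(V)\ge\ep g$. The word \emph{bounded} will mean bounded in terms of $\ep$. We take $N$ large in terms of $\ep$. Then $g$ is large too, since the gonality is at most $g+1$.

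Among all saturated systems on $C$, fix one which maximizes $r(V)-\frac\ep4\dim V$. Write $k,\tau,r$ for its invariants. Then $k\ge r\ge\ep g/2$, and
\begin{equation}\tag{M}
r(V')\le r-\tfrac\ep4\codim V'\qquad\text{for every saturated system }V'\subset V .
\end{equation}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] The linear series $T$ is birational, $E$ has no quotient $\cO_C$, and for general $\Pi$ the numbers $x_\gamma$ are distinct.
\item[(ii)] A general plane is regular.
\item[(iii)] For general $\gamma$, a general $\eta\in V(-\gamma)$ satisfies \textup{(S)}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The series $T$ has degree at most $2g-2$, and $\dim T\ge k-2$. So its map has bounded degree, hence degree one. A trivial quotient would make all the $\lambda_\gamma$ equal, contrary to Remark \ref{gen}(a). Thus the lines $\PP(E_\gamma^*)\subset\PP(V^*)$ are neither concurrent nor coplanar, and two general ones are disjoint. Together with birationality, this shows that the sections with two distinct zeros have codimension at least two in $V$. A general pencil misses them.

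(ii) Otherwise apply Lemma \ref{kernel} to $\cD=\Gr(2,V)$. We get $k(V_\ell)\ge k$, and $E_\ell=E$ by Remark \ref{gen}(b). So $r(V_\ell)\ge r$, contradicting (M).

(iii) Let $\eta$ move in a general pencil. The map $\eta\wedge:H^0(E)/V\to H^0(\det E)/T$ is generically injective, so it fails to be injective for at most $h^0(E)-n$ members. By Clifford's theorem, $h^0(E)\le\frac12\deg E+2$. So the map is injective for one of the $\deg E$ sections $\eta_\gamma$.
\end{proof}

By (ii), for general $\eta$ the number $p=\dim T/(\eta\wedge V)$ satisfies
\begin{equation}\label{p}
p=n-k+1,\qquad 2p=\dim T+2-k\le g+2-k .
\end{equation}

\begin{lemma}\label{proj}
For general $\gamma$, the space $V(-\gamma)$ generates $E(-\gamma)$.
\end{lemma}

\begin{proof}
Suppose that it fails to generate at $\gamma'$. If $\gamma'\ne\gamma$, the lines $\PP(E^*_\gamma)$ and $\PP(E^*_{\gamma'})$ meet at a point $\psi$. If $\gamma'=\gamma$, some local section $\psi$ of $E^*\subset V^*\otimes\cO_C$ has its derivative in $E_\gamma^*$. In both cases $T^*$ contains a pencil of forms divisible by $\psi$. It is spanned by $\ev_\gamma$ and by $\ev_{\gamma'}$ or the derivative of $\ev_\gamma$, respectively.

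As $\gamma$ varies, $\psi$ describes an irreducible curve $G$, of degree $e$ say, which meets all the lines. It is not a point, by Lemma \ref{basic}(i). An element $\theta\in\cK(\Pi)$ gives the section $u\cdot\theta\eta-\eta\cdot\theta u$ of $\cO_G(2)$. At a point of the line of $\gamma\in\Gamma$ its value is $\lambda_\gamma(\theta)u^2$. So these sections span a space of dimension at least $r$, and $2e+1\ge r$.

Let $\psi_1,\dots,\psi_e$ be the zeros of $\eta$ on $G$, and put $\mu_i(\theta)=\psi_i(\theta\eta)/\psi_i(u)$. If all the functionals $\mu_i$ were equal, the above sections would be pulled back from $\cO_{\PP^1}(2)$ by $\eta/u$, giving $r\le3$. The monodromy of a general hyperplane section is doubly transitive, so the $\mu_i$ are pairwise distinct. Fix a general $\theta$ and put $v=\theta\eta$.

Choose $\ell_i\ne0$ in the pencil at $\psi_i$ with $\ell_i(\eta,\cdot)=0$. It has rank two and $\ell_i(u,v)=0$, so $\ell_i(v,\cdot)=\mu_i\ell_i(u,\cdot)$. A relation $\sum c_i\ell_i=0$ therefore implies $\sum c_i\mu_i\ell_i\in\Ann\Pi=0$. Iterating, we see that the $\ell_i$ are independent. Hence $e\le p<n-1$, and $G$ is degenerate.

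A general line $\PP(E_\gamma^*)$ thus meets the span of $G$ in one point only. This excludes $\gamma'=\gamma$, since then the lines are tangent to $G$. If $\gamma'\ne\gamma$, we get a map $C\to G$ of degree $m\ge2$. It is defined by a quotient line bundle of $E$ whose kernel has a section, so $me\le\deg E$. Then $m$ is bounded, a contradiction.
\end{proof}

\begin{lemma}\label{local}
Let $\gamma\in C$ and $\eta,v\in V(-\gamma)$ be general. Then $k(V(-\gamma))=k-1$ and $\Ann\la\eta,v\ra=\CC\ev_\gamma$. The space $W(\eta,v)$ has dimension $k$ and maps onto $E_\gamma$.
\end{lemma}

\begin{proof}
By Lemmas \ref{basic}(iii) and \ref{proj} and by \eqref{endo}, $V(-\gamma)$ is a saturated system with $\tau(V(-\gamma))\le\tau$. So (M) gives $k(V(-\gamma))\le k-1$.

Put $P=\la\eta,v\ra$. Then $\cK(P)$ consists of sections of the rank three bundle
\[
\mathcal N=\ker\big(P^*\otimes E\to(\det E)(-\gamma)\big),\qquad\det\mathcal N=(\det E)(\gamma).
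\]
As $\det E$ is special and $\gamma$ is general, $\gamma$ is a base point of $\det\mathcal N$. So the image of $\cK(P)$ in $\mathcal N_\gamma$ has dimension at most $2$. The kernel has dimension $k(V(-\gamma))$, while $\dim\cK(P)=k+b(P)\ge k+1$. Hence equality holds everywhere.

Differentiation at $\gamma$ identifies $P$ with $E_\gamma$ and $\mathcal N_\gamma$ with $\mathfrak{sl}(P)$. A plane in $\mathfrak{sl}_2$, applied to a general vector, gives all of $\CC^2$. This proves the surjectivity.
\end{proof}

Take $\gamma,\eta,v$ satisfying these conclusions, and $u\in W(\eta,v)$ with $u(\gamma)\ne0$. There is $a\in W(\eta,v)$ with $(u\wedge a)(\gamma)\ne0$. Evaluating at $a$, we get:
\begin{itemize}
\item[(C)] no $\ell\in T^*$ has $\ell(\eta,\cdot)=0$ and $\ell(v,\cdot)=\ev_\gamma(u,\cdot)$. Equivalently, some maximal minor of $\la\eta,v-\mu u\ra\otimes V\to T$ has a simple zero at $\mu=0$.
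\end{itemize}
In particular $\la\eta,u\ra$ is regular for general $u\in W(\eta,v)$. We then call $(\gamma,\eta,u,v)$ a \emph{configuration}. The relation $u\in W(\eta,v)$ is symmetric in $u$ and $v$. So the configurations are also open in the irreducible family obtained by choosing $\gamma,\eta,u$ first, and then $v\in W(\eta,u)$ vanishing at $\gamma$. Thus, in a general configuration, both $\la\eta,v\ra\subset V(-\gamma)$ and $\la\eta,u\ra\subset V$ are general planes.

\begin{lemma}\label{rot}
For general $\Pi$, there is no decomposition $\cK(\Pi)=\mathfrak{sl}(\Pi)\oplus\cK_0$ in which all elements of $\cK_0$ are proportional over $\CC(C)$.
\end{lemma}

\begin{proof}
Suppose there is one, and take a general configuration with $\Pi=\la\eta,u\ra$. The space $\cK_0\eta$ has dimension $k-3$ and consists of sections of a line subbundle $L$. Since $v\in\Pi+\cK_0\eta$, we have $\cK_0\eta\subset W(\eta,v)$. So $L$ contains more than half of $W(\eta,v)$, and therefore does not depend on $u$. On the other hand $\lambda_\gamma(\cK_0)\ne0$ by Remark \ref{gen}, so $L_\gamma=\CC u(\gamma)$. But $u(\gamma)$ is a general vector of $E_\gamma$, by Lemma \ref{local}.
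\end{proof}

\section{The ruled surface of an extremal system}

Fix $0\ne\sigma\in H^0(K_C-\det E)$. For general $\eta,u\in V$ put $\Pi=\la\eta,u\ra$ and $W=W(\eta,u)$, and define a symmetric form on $T$ by
\begin{equation}\label{form}
(\omega\,|\,\omega')=\sum_{\gamma\in\Gamma}\frac{u(\gamma)}{\eta(\gamma)}\,\mathrm{Res}_\gamma\frac{\sigma\omega\omega'}{\eta\wedge u}.
\end{equation}
By the residue theorem, its kernel contains every element of $T$ of the form $\eta\wedge a$ with $a\in H^0(E)$. Let $A$ be the quotient of $T$ by the kernel. Using the form, we also view $A$ as a subspace of $T^*$. We have
\begin{equation}\label{dimA}
\dim A\le p,\qquad \dim A<\deg M\quad\text{for every quotient line bundle $M$ of $E$}.
\end{equation}
For the second inequality, let $\Delta$ be the divisor of the image of $\eta$ in $M$. Elements of $T$ vanishing on $\Delta$ have the form $\eta\wedge a$. As $\Delta$ moves, it imposes fewer than $\deg\Delta$ conditions on $\sigma T\subset H^0(K_C)$.

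Write $[a,a']$ for the class of $a\wedge a'$ in $A$. Then $[u,V]=A$ and $[u,W]=0$. The Pl\"ucker relation gives
\begin{equation}\label{pl}
\big([y,y']\,\big|\,[a,a']\big)=\big([y,a]\,\big|\,[y',a']\big)-\big([y,a']\,\big|\,[y',a]\big).
\end{equation}

\begin{lemma}
For $v\in W$, the rule $J_v[u,a]=[v,a]$ defines a self-adjoint operator on $A$. These operators commute, and $[W,W]=0$.
\end{lemma}

\begin{proof}
By \eqref{pl}, $([u,a]\,|\,[v,a'])$ is symmetric in $a,a'$. So $J_v$ is well defined and self-adjoint. Next, $[v,v']=J_v[u,v']=0$ for $v'\in W$. Now \eqref{pl} shows that $J_vJ_{v'}$ is self-adjoint.
\end{proof}

Let $Z$ be the spectrum of the algebra generated by the $J_v$. It is a finite subscheme of the affine space $\{z\in W^*:z(u)=1\}$, and $A=\bigoplus_{z\in Z}A_z$ orthogonally. An eigenvector of $J_v$ with eigenvalue $z(v)$ lies in $\Ann P_z$, where
\[
P_z=\la\eta,\ v-z(v)u\ra .
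\]

To see how these planes move, take $\theta\in\cK(\Pi)$ general and put $v=\theta\eta$ and $U=\Pi+\theta\Pi$. The space $U$ generates $E$, by Remark \ref{gen}(b). It has dimension four. Indeed, if $\theta$ mapped a nonzero vector of $\Pi$ into $\Pi$, then $\theta$ would lie in $\mathfrak{sl}(\Pi)$, because that vector has at most one zero, which is simple.

So the bivector $\vartheta=\theta\eta\wedge u+\eta\wedge\theta u\in\bigwedge^2U$ is nondegenerate, and
\[
Q=\{P\in\Gr(2,U):\ \vartheta\in P\wedge U\}
\]
is a smooth quadric in $\PP^4$. Write $P^\perp$ for its tangent hyperplane at $P$. The lines of $Q$ correspond to the points of $\PP(U)$. The line of $\eta$ consists of $\Pi$ and the planes $\la\eta,v-\mu u\ra$. Since $\vartheta$ maps to zero in $T$, we have a morphism
\[
j:C\to Q,\qquad j(\gamma)=U(-\gamma),\qquad\text{with}\quad\Gamma(P)=j^*(P^\perp).
\]
The cone $Q\cap\Pi^\perp$, minus its vertex, is the total space of $\cO_{\PP(\Pi)}(2)$. For $\gamma\in\Gamma$, the point $j(\gamma)$ has coordinates $(x_\gamma,\lambda_\gamma(\theta))$ on it.

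The pairs $(\vartheta,\Pi)$ form an irreducible variety of dimension $\dim\Gr(2,V)+k-3$. So we may also choose a general $\vartheta$ first, and then a general flag $\eta\in\Pi\in Q$.

Let $X'\subset Q$ be an irreducible surface of non-regular planes, and put $b=b(P)$ for general $P\in X'$. As $\vartheta$ varies, $X'$ sweeps out a variety $\cD\subset\Gr(2,V)$. Its planes fill a dense subset of $V$, since $X'$ meets every line of $Q$. The pairs $(\vartheta,P)$ depend on $\dim\Gr(2,V)+k-4$ parameters, and at most $k+b-3$ of them remain once $P$ is fixed. Hence $\codim\cD\le b+1$. Whenever $j(C)\not\subset P^\perp$, Lemma \ref{kernel} gives
\begin{equation}\label{count}
k(V_\ell)\ge k-1+\phi,\qquad k(V_\ell)\ge k+b-4s .
\end{equation}

\begin{proposition}\label{X1}
There is a unique irreducible surface $X_1\subset Q$ of non-regular planes containing $j(C)$. For a general flag, $X_1$ meets the line of $\eta$ at points $P_z$ with $z\in Z$ and $\dim A_z=1$. We call these $z$ \emph{principal}. They span a subspace of $W^*$ of dimension at least $r/3$. For general $P\in X_1$, the space $\Ann P$ is spanned by one form, of bounded rank.
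\end{proposition}

\begin{proof}
Keep $u$ and $\theta$ fixed, replace $\eta$ by $\eta-xu$, and let $x\to x_\gamma$. Exactly one coefficient in \eqref{form} has a pole. So the limit of the subspaces $A\subset T^*$ contains $\ev_\gamma$. The operator $J_v$ is characterized by $(J_v\ell)(u,\cdot)=\ell(v,\cdot)$. It extends to the limit, because $\Pi$ is regular.

Now $(\gamma,\eta_\gamma,u,\theta\eta_\gamma-\lambda_\gamma(\theta)u)$ is a general configuration. By Lemma \ref{local} and (C), $\lambda_\gamma(\theta)$ is a simple eigenvalue of the limit operator. It persists for nearby $x$. So $j(\gamma)$ is a limit of non-regular planes on general lines, and lies on a surface $X_1$ of such planes. By (C), the non-regular planes near $j(\gamma)$ lie on a single smooth surface, which gives uniqueness. The assertion on $A_z$ holds at every point of $X_1$ on the line, because the pairs consisting of a flag and such a point form an irreducible variety.

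As $x$ varies, the principal points describe a curve over $\PP(\Pi)$. Each $\theta\in\cK(\Pi)$ gives a section $z(\theta\eta)$ of the pull-back of $\cO(2)$ to its normalization. There are no poles, because the vertex $\Pi$ is not on $X_1$. The values of this section include all the $\lambda_\gamma(\theta)$, and it is zero if it vanishes on three fibres. This gives the bound $r/3$.

Finally let $P\in X_1$ be general. Then $b(P)=1$, and $k(V_\ell)\ge k-1$ by \eqref{count}. Let $P\to j(\gamma)$. The space $\cK(P)$ of the system $V_\ell$ tends to a subspace of the space $\cK(j(\gamma))$ of the system $V(-\gamma)$, hence to all of it by Lemma \ref{local}. So the limit of $V_\ell$ generates $E(-\gamma)$, by Remark \ref{gen}(b). Therefore $E_\ell$ has colength at most two in $E$, and $\tau(V_\ell)\le\tau+2$. By (M), $\codim V_\ell$ is bounded.
\end{proof}

\begin{lemma}\label{low}
Let $X'\subset Q$ be an irreducible surface of non-regular planes, of bounded degree. Then $b(P)$ is bounded for general $P\in X'$.
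\end{lemma}

\begin{proof}
We first describe $\Gamma(P)$. As $y$ moves on a general line of $Q$, the curves $X'\cap y^\perp$ form a pencil without fixed part, whose general member is smooth at a base point. Such a pencil is not composite. So $X'\cap y^\perp$ is reduced and irreducible for general $y\in Q$. The surfaces $X'$ form a bounded family, so the exceptional $y$ lie on a surface of bounded degree.

No surface of bounded degree contains $j(C)$. Indeed, by Remark \ref{gen}(a), $j(C)$ contains general points of $r$ distinct lines of the cone $Q\cap\Pi^\perp$. It follows that, for general $P\in X'$,
\[
\Gamma(P)=\Gamma'+D_0,
\]
where $D_0$ is fixed and $\Gamma'$ is reduced with transitive monodromy. If $D_0\ne0$, then $X'=Q\cap P_0^\perp$ for some $P_0\in j(C)$. In that case $D_0=j^{-1}(P_0)$, so the sections in $P_0$ vanish on $D_0$. Write $P=\la a,a_0\ra$, with $a_0\in P_0$ if $D_0\ne0$. For general $\ell\in\Ann P$ there are two cases.

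\smallskip
\noindent{\bf First case:} $V_\ell$ generates $E$ at no point of $\Gamma'$. Then $E_\ell\subset\cO_Ca\oplus\cO_C(D_0)a_0$, so $V_\ell=\CC a\oplus\mathcal Ua_0$ with $\mathcal U\subset H^0(D_0)$. By \eqref{count}, $\dim\mathcal U\ge k(V_\ell)-2\ge k-3$. In particular $D_0\ne0$.

Take $\Pi\in Q$ general, and represent $\vartheta$ by an isomorphism $\theta:\Pi\to P_0$. Then $a_0=\theta\eta$ with $\eta$ general. For $h\in\mathcal U$ we have $\eta\wedge h\theta u=u\wedge ha_0\in T$, so $h\theta u\in V$ by (S). Thus $\mathcal U\theta\subset\cK(\Pi)$. This subspace meets $\mathfrak{sl}(\Pi)$ trivially, since a line subbundle containing a nonzero section of $\Pi$ has degree at most one. By dimension, $\cK(\Pi)=\mathfrak{sl}(\Pi)\oplus\mathcal U\theta$. This contradicts Lemma \ref{rot}.

\smallskip
\noindent{\bf Second case:} $V_\ell$ generates $E$ along $\Gamma'$. Then $E_\ell=\cO_Ca+E(-c)$ for a divisor $0\le c\le D_0$. Let $\rho$ be the codimension in $V_\ell$ of $V_\ell(-c)=V_\ell\cap H^0(E(-c))$. The planes of $\cD$ in $V_\ell$ near $P$ meet $V_\ell(-c)$, so $\phi\ge\rho-1$.

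We claim that $\tau(V_\ell)\le\tau+\rho+3$. This is clear if $E_\ell$ is semistable. Otherwise let $0\to L\to E_\ell\to M\to0$ be the destabilizing sequence. Then $\Hom(M,L)$ has codimension at most one in $\End_0E_\ell$. Choose $a'\in V_\ell$ generating $M$ along $c$. On the elements $\Theta\in\Hom(M,L)$ preserving $V_\ell$, impose the $\rho$ conditions $\Theta a'\in V_\ell(-c)$. Then $\Theta$ preserves $E(-c)$, hence $E$, hence $V$. This proves the claim.

By \eqref{count} we get $r(V_\ell)\ge r-5$, so $s$ is bounded by (M). For a second general choice $(P',\ell')$ on $X'$ we have $V_\ell\cap V_{\ell'}\subset V_\ell(-c)$, whence $\rho\le2s$. The second inequality in \eqref{count} and $r(V_\ell)\le r$ now give $b\le6s+3$.
\end{proof}

\begin{proposition}\label{rank2}
For general $P\in X_1$, the generator $\ell$ of $\Ann P$ has rank two.
\end{proposition}

\begin{proof}
{\bf Step 1.} Write $P=P_z$ with $z$ principal. So $A_z=\CC\ell$, and we may assume $(\ell\,|\,\ell)=1$. Put $A'=\ell^\perp$ and $W_z=\ker z\subset W$. Choose $w\in V$ with $[u,w]=\ell$. Then $[W_z,w]=0$. For general $v_0\in W_z$, the operator $J_{v_0}$ is invertible on $A'$, and $a\mapsto\bar a=[v_0,a]$ maps $V$ onto $A'$.

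If $[v_0,y]=0$, then by \eqref{pl} there is a self-adjoint operator $I_y$ on $A'$ sending $\bar a$ to the projection of $[y,a]$. We have $I_u=J_{v_0}^{-1}$, and $I_y=J_yJ_{v_0}^{-1}$ for $y\in W_z$. By \eqref{pl} again, $I_w$ commutes with $I_y$ for $y\in W_z$, and
\begin{equation}\label{comm}
\ell(a,a')=\ell(u,a)\ell(w,a')-\ell(u,a')\ell(w,a)+\big((I_wI_u-I_uI_w)\bar a\,\big|\,\bar a'\big).
\end{equation}
It suffices to show that $I_u$ and $I_w$ commute.

The joint generalized eigenspaces of the $I_y$, $y\in W_z$, are the sums $\bigoplus A_{z'}$ over the points $z'\ne z$ of $Z$ on a line through $z$. Both $I_u$ and $I_w$ preserve them. Call the line \emph{active} if $I_u$ and $I_w$ do not commute on this sum. An active line meets the scheme $Z\setminus\{z\}$ in length at least two. Otherwise projection from $z$ would embed the corresponding component of $Z$, and there $I_u$ would be a polynomial in the $I_y$.

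\smallskip
{\bf Step 2.} Assume that active lines exist. By \eqref{comm} and Proposition \ref{X1}, their number is bounded. The number of points of $Z$ on each is bounded too. Indeed, the principal points are conjugate under monodromy. So if one of them lies on a line with $m$ points of $Z$, they all do. Choose successively a principal point outside the span of the lines already chosen, and such a line through it. We can do this at least $r/6$ times, and each time we find at least $m-1$ new points. Thus $(m-1)r/6\le\dim A\le g$.

Say that the points $z'\ne z$ of $Z$ on active lines are \emph{linked} to $z$. We have shown that their number is at most a bounded $N_1$.

\smallskip
{\bf Step 3.} Fix $\vartheta$ and vary the flag. The linked pairs $(P_z,P_{z'})$ sweep out at most $N_1$ irreducible threefolds $\mathcal I\subset X_1\times X'$, where $X'$ is a surface of non-regular planes. We claim that each such $X'$ has bounded degree.

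For general $y\in X_1$, the fibre $R_y\subset X'\cap y^\perp$ of $\mathcal I$ is a curve. It contains no line through $y$, and it meets a general line of $Q$ through $y$ in at most $N_1$ other points. Its multiplicity at $y$ is at most two. This is trivial if $X'\ne X_1$. If $X'=X_1$, it holds because the plane $T_yX_1$ is not contained in the tangent cone of $Q\cap y^\perp$. Projecting from $y$ onto a conic, we get $\deg R_y\le2N_1+2$.

Suppose that $\deg X'>(2N_1+2)^2$. The components $R$ of the curves $R_y$ cover $X'$. By the Hodge index theorem, they have $R^2=0$ on a resolution. So they form a one-parameter family, and each $R$ is orthogonal to a whole curve $R'$ of points $y$. Two orthogonal subspaces of $\CC^5$ cannot both have dimension at least three, so $R$ or $R'$ is a line. The orthogonal plane of a line of $Q$ meets $Q$ only in that line. Hence $R=R'$ is a line through $y$, a contradiction.

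\smallskip
{\bf Step 4.} By Step 3, the set $Z^0$ of points linked to some principal point has bounded cardinality. Let $z'\in Z^0$. By Lemma \ref{low}, the operator $J_v$ has a bounded number $b$ of Jordan blocks on $A_{z'}$. Its centralizer is a $\CC[J_v]$-module with at most $b^2$ generators, and so is the submodule $\cO_{Z,z'}$. Thus the tangent space of $Z$ at $z'$ has dimension at most $b^2$.

By Step 1, every principal point lies on a line which joins two points of $Z^0$ or is tangent to $Z$ at one of them. So the principal points span a space of bounded dimension. This contradicts Proposition \ref{X1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
{\bf Step 1: the surface.} Fix a general $\vartheta$. Let $\bar X\subset\PP(T^*)$ be the closure of the image of $X_1$ under $P\mapsto\Ann P$. It contains the points $\ev_\gamma$. It is a surface, since $P=U\cap V_\ell$ near $j(\gamma)$. By Proposition \ref{rank2}, it lies in the Grassmannian of rank two quotients of $V$. Its affine tangent space at a general $\ev_\gamma$ annihilates $V(-\gamma)\wedge V(-\gamma)$, which has codimension at most three in $T$ by Lemma \ref{local}. So $\bar X$ is smooth there.

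Let $X$ be a resolution of $\bar X$. Then $C$ maps birationally to a curve on $X$, which we also call $C$. The bundle $E$ extends to a bundle $\cE$ on $X$ generated by $V$. Put $H=\det\cE$, $c_2=c_2(\cE)$, $K=K_X$ and $q=q(X)$. The span of $V\wedge V$ in $H^0(H)$ is still $T$. A general section in $U$ has an isolated zero, so $c_2>0$.

We claim that, for general $(\eta,u)$, the $c_2$ zeros of $\eta$ are principal eigenvectors in $A$. Consider the quadruples $(\ell,\eta,u,v)$ with $\ell\in\bar X$, $\eta\in V_\ell$, $u\notin V_\ell$, $\la\eta,u\ra$ regular and $v\in W(\eta,u)$. As $\ell$ has rank two, $v-\mu u\in V_\ell$ for a unique $\mu$. The resulting $(\eta,u,v,\mu)$ form an irreducible hypersurface in the space of all such quadruples. So do those for which $\mu$ is a principal eigenvalue of $J_v$. Both hypersurfaces pass through a general configuration with $\mu=0$, so they coincide by (C). This proves the claim. Hence the zeros of $\eta$ impose independent conditions on $T$, and
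\begin{equation}\label{c2}
c_2\le\dim A\le p .
\end{equation}

{\bf Step 2: numerical invariants.} The curve $Y=\{\eta\wedge u=0\}\in|H|$ is smooth and connected. On it we have $0\to\cA\to\cE|_Y\to\cB\to0$, where $\cA$ is generated by $\Pi$ and has degree $c_2$. Since $T=\Pi\wedge V$, the zeros of $\eta$ impose independent conditions on $H^0(\cB)$. So $h^0(K_Y-\cB+\cA)=h^0(K_Y-\cB)$. As $\cA$ moves, both numbers are zero. Since $K|_Y=K_Y-\cB-\cA$, it follows that $p_g(X)=0$.

Form $\cK(\Pi)$ with $H^0(\cE)$ in place of $V$. Modulo $\mathfrak{sl}(\Pi)$, it embeds in $\Hom(\cA,\cB)$. It contains $\End_0\cE$, on which $\lambda$ vanishes. By Remark \ref{gen}(a) and Riemann--Roch on $Y$,
\begin{equation}\label{RR}
r\le3+\tfrac12(H^2-4c_2-KH)-\dim\End_0\cE .
\end{equation}
We now find a nef divisor $G$, and a subspace $\Lambda\subset H^0(G)$ without fixed curves which restricts injectively to $C$, such that
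\begin{equation}\label{G}
\dim\Lambda\ge r/2,\qquad GC\le2g-2,\qquad G^2<2g-2,\qquad -KG+q\ge r-2 .
\end{equation}

\emph{First case: $H^2\le4c_2+9$.} Take $G=H$ and $\Lambda=T$. Then \eqref{G} follows from \eqref{p}, \eqref{c2} and \eqref{RR}. In fact $-KG\ge2r-15$.

\emph{Second case: $H^2\ge4c_2+10$.} Apply Theorem \ref{bog}. Take $G=M$, and let $\Lambda$ be the image of $V$. We have $h^2(L-M)=0$. Otherwise $K$ would have volume at least $10$, which the Miyaoka--Yau inequality forbids when $p_g=0$. So $\dim\End_0\cE\ge\chi(L-M)$, and \eqref{RR} gives $r\le2+q-KM$. Moreover $M^2\le LM\le c_2\le p$.

Next, $\dim\Lambda\le c_2+2$. If $\Lambda$ maps $X$ onto a surface, this follows from $\dim\Lambda\le M^2+2$. If it is composed with a pencil, it follows from $\dim\Lambda\le LM+1$, as $L$ is big. By \eqref{p}, $\dim\Lambda<n$, so some nonzero $a\in V$ is a section of $L$. It is nonzero on $C$, whence $LC\ge0$ and $MC\le2g-2$. Wedging with $a$ embeds $\Lambda$ in $T$, so $\Lambda$ restricts injectively to $C$. Finally, $\lambda$ factors through $\Hom(\Pi,\Lambda)$, so $\dim\Lambda\ge r/2$.

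\smallskip
{\bf Step 3: the cover.} The surface $X$ is birationally ruled, because either $\chi(\cO_X)=1-q<0$ or $KG<0$. Suppose that it is covered by curves $R$ with $GR$ bounded. Each imposes at most $GR+1$ conditions on $\Lambda$. So a member of $\Lambda$ contains $\lfloor(\dim\Lambda-1)/(GR+1)\rfloor$ of them, and does not contain $C$. By \eqref{G}, $CR$ is then bounded.

If $q=0$, apply Theorem \ref{mm} to components of general members of $\Lambda$. We get a covering family of rational curves $R$ with $GR$ bounded. By Riemann--Roch, $h^0(R)\ge2$. No member of $|R|$ contains $C$, since $GC\ge\dim\Lambda-1>GR$. So $C$ has bounded gonality, a contradiction.

If $q\ge1$, let $R$ be a general fibre of the ruling and put $m=GR$. It is enough to show that $m$ is bounded and $CR\ne1$, for then the ruling contradicts primitivity.

Suppose that $m\ge1$. Write $G=G_0-\sum m_iE_i$, where $G_0$ comes from a minimal model and the $E_i$ are the total exceptional divisors. Then $0\le m_i\le m$, and
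\[
-KG=\frac{G^2}m-2m(q-1)+\sum\Big(\frac{m_i^2}m-m_i\Big)\le\frac{G^2}m-2m(q-1).
\]
With \eqref{G} this gives $G^2/m\ge r+q-4$, so $m$ is bounded. In the first case of Step 2 we get $2(q-1)\le G^2<2g-2$. In the second we get $q\le G^2\le p$. Either way $q<g$, so $CR\ne1$.

Suppose finally that $m=0$ and $CR=1$. We are in the second case, and $M$ is numerically equivalent to $(MC)R$. So $c_2\ge LM\ge MC$. But the image of $E$ in $M|_C$ is a quotient line bundle of degree at most $MC$. This contradicts \eqref{dimA} and \eqref{c2}.
\end{proof}

\section{The relative irregularity of primitive fibrations}

Let $E$ be a rank two bundle with canonical determinant on an $N$-primitive curve. Suppose that its sections generate a subsheaf $E'$ of rank two. Theorem \ref{key}, applied to $(E',H^0(E))$, gives
\begin{equation}\label{use}
2h^0(E)\le h^0(\det E')+\dim\End_0E'+\ep g .
\end{equation}
If $E'$ is semistable, then $\dim\End_0E'\le3$. Otherwise there is a destabilizing sequence $0\to L'\to E'\to M\to0$, and $\dim\End_0E'\le h^0(L'-M)+1$. Since $\ep$ is arbitrary and $g\ge N$, it suffices to prove the theorems with errors $O(\ep g+1)$.

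\begin{proof}[Proof of Theorem \ref{cliff}]
(i) If the sections of $E$ generate a sheaf of rank one, its degree is at most $g-1$ and Clifford's theorem applies. Otherwise let $c$ be the colength of $E'$. Clifford's theorem gives $h^0(\det E')\le g-c/2$. If $E'$ is unstable, then $\deg(L'-M)\le c$ because $E$ is semistable, so $h^0(L'-M)\le c/2+1$. Now use \eqref{use}.

(ii) Choose $L$, of degree $d\in[0,2g-2]$, maximizing $\varphi=h^0(L)-d^2/(4g-4)$. This quantity is invariant under Serre duality, so we may assume $d\le g-1$. By maximality, $L$ and $K_C-L$ have no base points. Apply \eqref{use} to their direct sum:
\[
4\varphi+g-1+\frac{(g-1-d)^2}{g-1}\ \le\ g+2+h^0(K_C-2L)+\ep g\ \le\ g+2+\varphi+\frac{(g-1-d)^2}{g-1}+\ep g .
\]
Hence $3\varphi\le\ep g+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bundle $\Omega^1_S|_F$ is an extension of $K_F$ by $\cO_F$, and has at least $q_f+1$ sections. So (i) follows from Theorem \ref{cliff}(i). For (ii) we must also use that holomorphic forms are closed. We may assume $q_f\ge2$.

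\smallskip
{\bf Step 1.} Let $C$ be the generic fibre, over $\Bbbk=\CC(B)$, and let $E=\Omega^1_S|_C$. The results above apply to it, because $\bar\Bbbk\cong\CC$ and $N$-primitivity is a constructible condition. Choose a nonconstant $t\in\Bbbk$, and holomorphic forms $\omega_1,\dots,\omega_{q_f}$ on $S$ which are independent on $F$. Let $V\subset H^0(E)$ be the $\Bbbk$-span of $dt$ and the $\omega_i$. Differentiating the coefficients with respect to $t$ defines $\nabla:V\to V$, with
\[
da=dt\wedge\nabla a .
\]

By \eqref{use}, we may assume that $E'$ is unstable. Let $L\subset E$ be the saturation of $L'$. It has positive degree, so it does not contain $dt$. Let $\partial$ be the rational vector field on $S$ annihilated by $L$ with $\partial t=1$. Let $D$ be the divisor of the image of $dt$ in $M$, and put $d=\deg D$. Contraction with $\partial$ maps $H^0(E)$ to $H^0(D)$.

Suppose that $d=0$. Then we can subtract from each $\omega_i$ a rational form on $B$ so as to obtain a closed section of $L$. As in the Castelnuovo--de Franchis theorem, these proportional closed forms are pulled back from a curve $B'$. They are regular and independent on $F$, so $F$ dominates $B'$ and $g(B')\ge q_f$. As $f$ is not isotrivial, $F\to B'$ has degree at least two. Hence $q_f\le(g+1)/2$.

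Now let $d>0$. Choose $u\in H^0(E)$ generating $M$ along $D$, and put
\[
V_0=V\cap H^0(L),\qquad\cT=\{\Theta\in\Hom(M,L'):\ \Theta\,dt\in V_0,\ \Theta u\in V_0\}.
\]
The codimension of $\cT$ is at most $2(h^0(E)-q_f-1)$. So \eqref{use} gives
\begin{equation}\label{T}
2q_f\le g+\dim\cT+\ep g .
\end{equation}

{\bf Step 2.} For $a\in V_0$, the Lie derivative along $\partial$ is $\partial a=\nabla a-(\iota_\partial\nabla a)\,dt$. The map
\[
\beta:V_0\to H^0(D)/\Bbbk,\qquad\beta(a)=\iota_\partial\nabla a,
\]
is $\Bbbk$-linear. The poles of $\beta(a)$ are those of $\partial a$, and $\partial a\in V_0$ if $\beta(a)=0$.

Take a point of $D$, of multiplicity $m'$. There $L'=L$, because $dt$ does not vanish as a section of $E$. Let $m\ge m'$ be the order of vanishing of $dt$ in $E/L$. The point corresponds to a horizontal curve $\{z=0\}$ on $S$. Along this curve, $z^m\partial$ is a generically nonzero vertical field. So $\partial z$ has a pole of order exactly $m$. Writing a section of $L$ as a multiple of the differential of a local first integral, we obtain
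\begin{equation}\label{ord}
\ord\partial a=\ord a-(m+1)\qquad\text{whenever }\ord a\ne0 .
\end{equation}
Let $D'\le D$ be the divisor with multiplicities $\min\{m',m+1-m'\}$. Put $D_i=D'$ for odd $i$ and $D_i=D$ for even $i$.

For $\Theta\in\cT$, put $a=\Theta\,dt$ and $a'=\Theta u$. Then $\ord a=\ord\Theta+m'$ and $\ord a'=\ord\Theta$. Define subspaces by $\cT_0=\cT$ and
\[
\cT_{2i+1}=\{\Theta\in\cT_{2i}:\beta(\partial^ia)=0\},\qquad
\cT_{2i+2}=\{\Theta\in\cT_{2i+1}:\beta(\partial^ia')=0\}.
\]
The conditions make sense and are $\Bbbk$-linear, because $\beta$ kills the lower derivatives.

Assume inductively that $\ord\Theta\ge i(m+1)$ on $\cT_{2i}$. By \eqref{ord}, $\beta(\partial^ia)$ lies in $H^0(D')/\Bbbk$, and $\ord\Theta\ge(i+1)(m+1)-m'$ on $\cT_{2i+1}$. Applying \eqref{ord} to $a'$, we get $\ord\Theta\ge(i+1)(m+1)$ on $\cT_{2i+2}$. In particular the elements of $\cT_h$ vanish on $D_1+\dots+D_h$. So for every $h$,
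\begin{equation}\label{sum}
\dim\cT\le\sum_{i=1}^h\big(h^0(D_i)-1\big)+h^0(L'-M-D_1-\dots-D_h).
\end{equation}

{\bf Step 3.} Take the largest $h$ for which the last line bundle has non-negative degree. All the line bundles in \eqref{sum} then have degree at most $d$, and their degrees add up to $\deg(L'-M)\le2g-2-2d$.

If $d\ge g/32$, then $h\le130$. By Theorem \ref{cliff}(ii),
\[
\dim\cT\le\frac{d(2g-2-2d)}{4(g-1)}+O(\ep g+1)\le\frac g8+O(\ep g+1).
\]

If $d<g/32$, every linear series of degree $e\le d$ has projective dimension $\nu\le e/16$. Otherwise its map would have degree less than $16$, so it would be birational, and Castelnuovo's bound would give $g\le e^2/(\nu-1)\le32e<g$. Hence $\dim\cT\le g/8+1$.

In both cases \eqref{T} gives $q_f\le\frac9{16}g+O(\ep g+1)$.
\end{proof}

\begin{example}
The leading terms in Theorem \ref{cliff} cannot be lowered. A very general plane curve of degree $2m+3$ has gonality $2m+2$ and simple Jacobian, so it is $(2m+1)$-primitive. Its genus is $(m+1)(2m+1)$. The semistable bundle $\cO(m)^{\oplus2}$ has canonical determinant and $(m+1)(m+2)>g/2$ sections. The bundles $\cO(i)$, $0\le i\le2m$, attain the bound (ii) up to $O(\sqrt g)$.
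\end{example}

\begin{remark}
The proof of Theorem \ref{main}(i) bounds the whole kernel of the cup product with the Kodaira--Spencer class. So the same bound holds for the rank of the flat unitary summand of $f_*\omega_{S/B}$, which lies in that kernel \cite{GST}.
\end{remark}

\end{document}
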